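\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{known}{Theorem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Mc}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\gE}{\gamma_{\mathrm E}}

\title{Upward deviations of the range of the planar random walk:\\ the exact rate, the Edwards polymer and sub-ballisticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

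\begin{document}
\maketitle

\begin{abstract}
We determine the cost and the mechanism of an unusually large range for centred planar random walks of finite variance. A single formula with a universal constant covers all deviations between the fluctuation scale and the linear scale. It proves a conjecture of Bass, Chen and Rosen and gives the exact rate on the scale of the mean. For the conditioned walk we prove a process-level large deviation principle, whose zeros are the equilibrium states of the planar Edwards polymer at one particular coupling. We show that the Edwards polymer is sub-ballistic at every coupling. Given an exponential moment, so is the conditioned walk.
\end{abstract}

\section{Introduction}

Let $S_n=X_1+\dots+X_n$ be a centred random walk on $\Z^2$ with covariance matrix $\Gamma$. Its range is
\[
R_n=\#\{S_1,\dots,S_n\}.
\]
The classical results \cite{DE,JP} show that $ER_n\sim\kappa n/\log n$, where $\kappa=2\pi\sqrt{\det\Gamma}$, and that the fluctuations are of order $n/\log^2n$. Le Gall \cite{LG} identified their limit as a negative multiple of the renormalized self-intersection local time $\gamma_1$ of planar Brownian motion.

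A small range is produced by folding. Its cost was computed in \cite{DV79} for very small values. On the scale of the mean it was computed by van den Berg, Bolthausen and den Hollander \cite{BBH} for the Wiener sausage, and by Liu and Vogel \cite{LV} for the planar walk. In each case the answer is a variational problem for a density profile. See \cite{EP} for the conditioned walk in dimension $d\ge3$.

A large range is produced by self-repulsion, and much less is known about it. Hamana and Kesten \cite{HK} proved that
\begin{equation}\label{psi}
\psi(x)=-\lim_{n\to\infty}\frac1n\log P(R_n\ge xn)
\end{equation}
exists. For deviations slightly above the fluctuation scale, Bass, Chen and Rosen \cite{BCR}, building on \cite{BK}, obtained upper and lower bounds with different constants in the exponent. The constant in their upper bound is one that Bass and Chen \cite{BC} had attached to the lower tail of $\gamma_1$. They conjectured that it is sharp \cite[Remark 1.2]{BCR}. The scales in between were treated recently.

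\begin{known}[Popov and Vogel \cite{PV}]
For a symmetric, genuinely planar walk of finite variance there are $c,C>0$ such that, whenever $\theta\ge1$ and $\theta ER_n\le n$,
\[
\exp(-Cn^{1-1/\theta})\le P(R_n\ge\theta ER_n)\le\exp(-cn^{1-1/\theta}).
\]
\end{known}

The lower bounds in \cite{BCR,PV} make the walk advance steadily in one direction. These works leave open both the true rate and the behaviour of the conditioned walk.

The continuum model of self-repulsion is the Edwards measure
\begin{equation}\label{edwards}
\dd\QQ_{a,T}=\frac{e^{-2\pi a\gamma_T}}{\EE e^{-2\pi a\gamma_T}}\dd\PP,\qquad a>0,
\end{equation}
where $\PP$ is planar Wiener measure. It was constructed by Varadhan \cite{Va}. Its one-dimensional version is ballistic and is the weak-coupling limit of lattice polymers, see \cite{HHK}. For self-avoiding walk on $\Z^d$, $d\ge2$, sub-ballisticity is a theorem of Duminil-Copin and Hammond \cite{DH}. It has been extended to other lattice polymers \cite{Sm} and made quantitative \cite{APPP}. We know of no such result for \eqref{edwards}. The lattice argument uses renewal points of bridges, which Brownian paths do not have.

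We find the exact rate at all scales between $n/\log^2 n$ and $n$, and describe the conditioned walk. If the walk must discover new sites at the average rate that is normal for $m$ steps, then on the time scale $m$ it becomes an Edwards polymer. We also prove that this polymer has zero speed. Consequently, no ballistic strategy attains the true rate.

Section \ref{main} contains the statements and Section \ref{proof} the proofs. The Appendix treats the variational problem and two technical lemmas. Section \ref{glossary} lists the notation.

\section{Main Results and Setting}\label{main}

The increments $X_i$ are i.i.d.\ and satisfy the following.
\begin{itemize}
\item \textbf{Moments:} $EX_1=0$ and $E|X_1|^2<\infty$.
\item \textbf{Support:} the support of $X_1$ generates the group $\Z^2$.
\end{itemize}
Symmetry is not assumed. For integers $m\le n$ put
\[
r(m)=\frac{ER_m}{m},\qquad N=\lfloor n/m\rfloor,\qquad A_{n,m}=\{R_n\ge n\,r(m)\}.
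\]
Limits involving both $n$ and $m$ are taken as $m\to\infty$ and $n/m\to\infty$, with no other relation between them.

Let $\Omega$ be the space of continuous paths $\omega\colon[0,\infty)\to\R^2$ with $\omega(0)=0$, under locally uniform convergence. The shifts are $\theta_s\omega=\omega(s+\cdot)-\omega(s)$. Let $p_\eps$ be the heat kernel. For intervals $I,J$ with disjoint interiors define, as limits in $L^2(\PP)$,
\begin{align*}
\alpha(I,J)&=2\pi\lim_{\eps\downarrow0}\int_I\int_Jp_\eps(\omega(t)-\omega(s))\dd t\dd s,\\
\gamma_T&=\lim_{\eps\downarrow0}\iint_{0<s<t<T}\big[p_\eps(\omega(t)-\omega(s))-p_{\eps+t-s}(0)\big]\dd s\dd t.
\end{align*}
We call $U_T=2\pi\gamma_T+T\log T$ the \emph{energy}. The following facts are collected in \cite[Section 2]{BC}. The variable $\gamma_T$ has the law of $T\gamma_1$. We have $\EE e^{-a\gamma_1}<\infty$ for all $a>0$. Both $\gamma_1$ and $\alpha([0,1],[1,2])$ have some finite positive exponential moment. Finally, almost surely,
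\begin{equation}\label{superU}
U_{s+t}=U_s+U_t\circ\theta_s+\alpha([0,s],[s,s+t]).
\end{equation}
Thus $\log\EE e^{-U_T}$ is subadditive, and we define $\Lambda$ by
\begin{equation}\label{Lambda}
\lim_{T\to\infty}\frac1T\log\EE e^{-U_T}=-1-\log\Lambda .
\end{equation}
This is the constant $L\in(0,\infty)$ of \cite[Theorem 1.3 and proof of Theorem 3.2]{BC}.

\begin{theorem}\label{rate}
$\displaystyle\lim\frac mn\log P\Big(\frac{R_n}{n}\ge\frac{ER_m}{m}\Big)=-\Lambda$.
\end{theorem}

To describe the conditioned walk, set $S^{(m)}(t)=(m\Gamma)^{-1/2}S_{mt}$, with linear interpolation, and let
\[
L_{n,m}=\frac1N\sum_{i=0}^{N-1}\delta_{\theta_iS^{(m)}}.
\]
This is a random element of $\Mc_1(\Omega)$, the probability measures on $\Omega$ with the weak topology. Write $H(\cdot|\cdot)$ for relative entropy, and $H_T(Q)$ for the entropy of $Q$ relative to $\PP$ on the time interval $[0,T]$. Let $\Sc$ be the set of $\theta_1$-invariant $Q\in\Mc_1(\Omega)$ whose specific entropy $h(Q)$ is finite. Here and for the specific energy $u$ we use the definitions
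\begin{equation}\label{hu}
h(Q)=\sup_{T\in\mathbb N}\frac{H_T(Q)}T,\qquad
u(Q)=\sup_{T\in\mathbb N}\frac{E_QU_T}{T}=E_Q\Big[U_1+\sum_{j\ge1}\alpha([0,1],[j,j+1])\Big].
\end{equation}
Both suprema are limits. For $Q\in\Sc$, finite entropy makes $U_T$ well defined and integrable, so $u(Q)\in(-\infty,\infty]$. The minimizers of $h+au$ on $\Sc$ are the \emph{equilibrium states} of the Edwards model at coupling $a$. We denote their set by $\Ec_a$. It contains every limit point of the shift-averaged measures $\QQ_{a,T}$, see Proposition \ref{varprin}.

\begin{theorem}\label{ldp}
Under $P(\,\cdot\mid A_{n,m})$, the measures $L_{n,m}$ satisfy a large deviation principle with speed $n/m$ and good rate function
\[
I(Q)=\begin{cases}h(Q)-\Lambda&\text{if }Q\in\Sc\text{ and }u(Q)\le0,\\+\infty&\text{otherwise.}\end{cases}
\]
The zero set of $I$ is $\Ec_\Lambda$.
\end{theorem}

A walk that advances by order $\sqrt m$ every $m$ steps travels a distance of order $n/\sqrt m$. The next theorem rules this out.

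\begin{theorem}\label{subball}
Let $\eps>0$.
\begin{enumerate}
\item[(a)] For every $a>0$,
\[
\limsup_{T\to\infty}\frac1T\log\QQ_{a,T}\Big(\max_{t\le T}|\omega(t)|\ge\eps T\Big)<0.
\]
\item[(b)] If $Ee^{c|X_1|}<\infty$ for some $c>0$, then
\[
\limsup\frac mn\log P\Big(\max_{k\le n}|S_k|\ge\frac{\eps n}{\sqrt m}\;\Big|\;A_{n,m}\Big)<0.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Every threshold $y_n$ with $y_n=o(n)$ and $y_n-ER_n\gg n/\log^2n$ lies between $nr(m+1)$ and $nr(m)$ for some $m$ with $1\ll m\ll n$. So Theorem \ref{rate} covers all such thresholds.
\item The cheapest Brownian motion with drift that satisfies $u\le 0$ has entropy $e^{1-\gE}$, where $\gE$ is Euler's constant, see \eqref{drift}. Proposition \ref{pivot} gives the strict inequality $\Lambda<e^{1-\gE}$.
\item We do not obtain a closed form for $\Lambda$, and we do not prove that $\Ec_\Lambda$ is a single point. The exponent predicted for self-avoiding walk suggests a displacement of order $\sqrt m\,(n/m)^{3/4}$, which we do not prove either.
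\end{enumerate}
\end{remark}

Let $G(n)=\sum_{k=0}^nP(S_k=0)$. The first consequence is the conjecture from \cite{BCR}.

\begin{corollary}\label{bcr}
If $b_n\to\infty$ and $\log b_n=o(\sqrt{\log n})$, then
\[
\lim_{n\to\infty}\frac1{b_n}\log P\Big(R_n-ER_n\ge\frac{n}{G(n)^2}\big(G(n)-G(\lfloor n/b_n\rfloor)\big)\Big)=-\Lambda.
\]
\end{corollary}

The formulas become explicit when the limit
\begin{equation}\label{cS}
c_S=\lim_{n\to\infty}n^{-1}e^{\kappa G(n)-1}\in(0,\infty)
\end{equation}
exists. By the local limit theorem this holds if $E|X_1|^3<\infty$, and hence for the walks of \cite{LV}. For simple random walk, $\kappa=\pi$ and $\pi G(n)=\log(8n)+\gE+o(1)$, so $c_S=8e^{\gE-1}$.

\begin{corollary}\label{explicit}
Assume \eqref{cS}.
\begin{enumerate}
\item[(a)] For $b>\kappa$ and $\theta>1$, as $n\to\infty$,
\[
\log P\Big(R_n\ge\frac{bn}{\log n}\Big)\sim-\Lambda c_S\,n^{1-\kappa/b},\qquad
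\log P(R_n\ge\theta ER_n)\sim-\Lambda(c_Sn)^{1-1/\theta}.
\]
\item[(b)] The rate function \eqref{psi} satisfies $\psi(x)\sim\Lambda c_S\,e^{-\kappa/x}$ as $x\downarrow0$.
\item[(c)] Almost surely,
\[
\limsup_{n\to\infty}\Big[\frac{\log^2n}{\kappa n}(R_n-ER_n)-\log\log\log n\Big]=-\log\Lambda .
\]
\end{enumerate}
\end{corollary}

Part (c) adds the second term to the law of the iterated logarithm of \cite{BK,BCR}.

\section{Proof of Theorems \ref{rate}--\ref{subball}}\label{proof}

Section \ref{blocks} compares the range of finitely many blocks of length $m$ with the energy $U$. Section \ref{upper} passes to infinitely many blocks by an entropy argument and gives the upper bound. The lower bound, in Section \ref{lower}, joins independent pieces of a stationary process so that they hardly meet. Section \ref{rot} uses rotations to exclude a non-zero speed. Section \ref{conclusion} combines these steps.

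\subsection{The random walk on the scale $m$}\label{blocks}

Put $\sigma_m=mr(m)^2/\kappa$. Let $J_m$ be the number of common points of the ranges of two independent $m$-step walks. We use two published results on the walk. By \cite[Section 2 and Theorem 6.9]{LR}, for each $t>0$,
\begin{equation}\label{mean}
G(m)\sim\frac{\log m}\kappa,\qquad G(\lfloor tm\rfloor)-G(m)\to\frac{\log t}\kappa,\qquad\frac\kappa{r(m)}=\kappa G(m)-1+o(1).
\end{equation}
In particular $\sigma_m\sim\kappa m/\log^2m$. By \cite{LG},
\begin{equation}\label{legall}
EJ_m^2/\sigma_m^2\longrightarrow\EE\big[\alpha([0,1],[1,2])^2\big].
\end{equation}
Both are restated in \cite[Section 2]{BCR}. The function $r$ is non-increasing, because $ER_k-ER_{k-1}$ is the probability of no return in $k-1$ steps.

Let $J$ count the sites visited in both of two disjoint time intervals, of lengths $k$ and $l$. Let $\Delta$ be the displacement between the intervals. Reverse time in the first interval, write $E[J^2\mid\Delta]$ as a sum over pairs of sites, and apply the Cauchy--Schwarz inequality. This gives
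\begin{equation}\label{overlap}
E[J^2\mid\Delta]^{1/2}\le1+(EJ_k^2\,EJ_l^2)^{1/4}\le C\sqrt{\sigma_k\sigma_l}.
\end{equation}

By the theorems of Donsker and Skorokhod, the paths $S^{(m)}|_{[0,1]}$, $m\ge1$, can be defined on one space so that they converge almost surely to a Brownian motion. From now on $P$ is the product of copies of this space indexed by $0,1,2,\dots$. Concatenation gives all the paths $S^{(m)}$ and a Brownian motion $B$, with $S^{(m)}\to B$ almost surely. For integer $i$, the shift $\theta_i$ acts on the coordinates of the product.

For $T\in\mathbb N$ define
\[
V_T=\frac{T\,ER_m-R_{Tm}}{\sigma_m},\qquad\text{so that}\qquad V_{T+T'}\ge V_T+V_{T'}\circ\theta_T .
\]
We allow $m=\infty$, which means $S^{(\infty)}=B$ and $V_T=U_T(B)$. The next two lemmas are proved in the Appendix.

\begin{lemma}\label{subg}
There is $C$ such that $Ee^{\lambda(R_l-ER_l)}\le e^{C\lambda^2\sigma_l^2}$ and $\operatorname{Var}R_l\le C\sigma_l^2$ for all $l\ge1$ and $\lambda\ge0$. Moreover, for all $M,\lambda>0$,
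\begin{equation}\label{rest}
\sup_m\sup_{l\le Mm}E\exp\Big(\lambda\,\frac{R_l-l\,r(m)}{\sigma_m}\Big)<\infty.
\end{equation}
\end{lemma}

\begin{lemma}\label{inv}
For each $T\in\mathbb N$, we have $V_T\to U_T(B)$ in $L^1(P)$ as $m\to\infty$.
\end{lemma}

\subsection{Entropy bounds and the upper bound}\label{upper}

This subsection follows the entropy approach to conditioning \cite{Cs} and to process-level large deviations \cite{DV83}. Recall the entropy inequality
\begin{equation}\label{ent}
E_\nu Y\le H(\nu|P)+\log Ee^Y.
\end{equation}
Call a sequence $Y_k\ge0$ \emph{light} if $\limsup_kEe^{\lambda Y_k}<\infty$ for every $\lambda$. Apply \eqref{ent} to large multiples of an indicator, of $(Y_k-K)^+$, and of a maximum. This yields the following.
\begin{enumerate}
\item[(E1)] If $H(\nu_k|P)$ is bounded, then tightness under $P$ implies tightness under $\nu_k$. Also, $\lim_{K\to\infty}\limsup_kE_{\nu_k}(Y_k-K)^+=0$ for light $Y_k$.
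\item[(E2)] If $N_k\to\infty$ and $H(\nu_k|P)=O(N_k)$, then $E_{\nu_k}\max_{i\le N_k}Y_k\circ\theta_i=o(N_k)$ for light $Y_k$.
\end{enumerate}
For fixed $T$ the negative parts $V_T^-$ are light, by superadditivity and Lemma \ref{subg}. The same holds for $m=\infty$.

\begin{proposition}\label{compact}
Consider a sequence of triples $(m,N,\nu)$ with $N\to\infty$, with $m\to\infty$ or $m\equiv\infty$, and with $H(\nu|P)=O(N)$. Then the measures $\bar Q=N^{-1}\sum_{i<N}\nu(\theta_iS^{(m)}\in\cdot)$ are tight. If they converge to $Q$, then $Q\in\Sc$ and
\[
h(Q)\le\liminf\frac{H(\nu|P)}N,\qquad u(Q)\le\liminf\frac{E_\nu V_N}N .
\]
If in addition $m\equiv\infty$, or $X_1$ has an exponential moment, then
\begin{equation}\label{speed}
\limsup\frac1NE_\nu\max_{t\le N+1}|S^{(m)}(t)|\le\inf_{T\in\mathbb N}\frac{E_Q|\omega(T)|}T .
\end{equation}
\end{proposition}

\begin{proof}
Fix $T$. Let $\nu^T$ be the average over $0\le i\le N-T$ of the $\nu$-laws of the coordinates $i,\dots,i+T-1$. Entropy relative to a product measure is convex, and it is superadditive over disjoint sets of coordinates. Grouping the indices $i$ modulo $T$ gives
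\[
H(\nu^T|P)\le\frac{T}{N-T+1}H(\nu|P)=O(1).
\]
The laws on $[0,T]$ given by $\nu^T$ and by $\bar Q$ differ by $O(T/N)$ in total variation. Tightness therefore follows from (E1). Any limit $Q$ is $\theta_1$-invariant.

Under $P$, the pair $(S^{(m)}|_{[0,T]},V_T)$ converges in law to $(B|_{[0,T]},U_T(B))$. So it is tight under $\nu^T$. Relative entropy is jointly lower semicontinuous. This gives $H_T(Q)\le T\liminf H(\nu|P)/N$. It also shows that every limit law of the pair under $\nu^T$ is absolutely continuous with respect to the law of $(B|_{[0,T]},U_T(B))$. Such a limit lives on the graph of $U_T$, and hence is the $Q$-law of $(\omega|_{[0,T]},U_T)$. Since $V_T^-$ is light, (E1) gives
\begin{equation}\label{lsc}
E_QU_T\le\liminf E_{\nu^T}V_T.
\end{equation}
Now cut $[0,N]$ into intervals of length $T$ and at most $2T$ unit intervals. Use superadditivity and average over the $T$ possible offsets:
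\[
V_N\ge\frac1T\sum_{i=0}^{N-T}V_T\circ\theta_i-2T\max_{i\le N}V_1^-\circ\theta_i .
\]
By (E2) and \eqref{lsc}, $\liminf E_\nu V_N/N\ge E_QU_T/T$. Take the supremum over $T$.

For \eqref{speed}, the variable $Y=\max_{t\le1}|S^{(m)}(t)|$ is light by Doob's inequality. The same cutting gives
\[
\max_{t\le N+1}|S^{(m)}(t)|\le\frac1T\sum_{i=0}^{N-T}|\theta_iS^{(m)}(T)|+(2T+1)\max_{i\le N}Y\circ\theta_i .
\]
By (E1), $E_{\nu^T}|S^{(m)}(T)|\to E_Q|\omega(T)|$. By (E2), the last term has $\nu$-mean $o(N)$.
\end{proof}

\begin{proposition}\label{ub}
For every closed $\mathcal C\subset\Mc_1(\Omega)$,
\[
\limsup\frac1N\log P(A_{n,m},\,L_{n,m}\in\mathcal C)\le-\inf\{h(Q)\colon Q\in\mathcal C\cap\Sc,\ u(Q)\le0\}.
\]
\end{proposition}

\begin{proof}
Take a sequence along which the probability equals $e^{-(c+o(1))N}$ with $c<\infty$, and condition on the event. By Proposition \ref{compact}, the conditional means of $L_{n,m}$ are tight. Hence so are its conditional laws. Pass to a subsequence along which these laws converge, and pick $Q\in\mathcal C$ in the support of the limit.

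Each ball around $Q$ eventually has conditional probability bounded away from zero. We may therefore intersect the event with the requirement that $L_{n,m}$ lie in a slowly shrinking ball around $Q$, without changing the exponent $c$. Let $\nu$ be $P$ conditioned on this smaller event. Then $H(\nu|P)/N\to c$ and $\bar Q\to Q$. So $Q\in\Sc$ and $h(Q)\le c$.

Put $l=n-Nm$. On $A_{n,m}$, subadditivity of the range gives $V_N\le(R_l\circ\theta_N-l\,r(m))/\sigma_m$. By \eqref{rest} and (E2), $E_\nu V_N\le o(N)$. Hence $u(Q)\le0$.
\end{proof}

\subsection{The lower bound}\label{lower}

Let $\PP_w$ be the law of Brownian motion with drift $w\ne0$. The definition of $\gamma_T$ gives
\[
\EE_wU_T=T\log T-\int_0^T(T-s)\big(1-e^{-|w|^2s/2}\big)\frac{\dd s}s .
\]
Therefore
\begin{equation}\label{drift}
h(\PP_w)=\frac{|w|^2}2,\qquad u(\PP_w)=1-\gE-\log\frac{|w|^2}2 .
\end{equation}
In particular $u(\PP_w)<0$ for $|w|\ge2$.

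\begin{proposition}\label{lb}
Let $Q\in\Sc$ satisfy $u(Q)\le0$, and let $\mathcal O$ be a neighbourhood of $Q$. Then
\[
\liminf\frac1N\log P(A_{n,m},\,L_{n,m}\in\mathcal O)\ge-h(Q).
\]
\end{proposition}

The idea of separating pieces by a random displacement comes from \cite{HK}. Here the connecting pieces cannot be discarded, because $\sigma_m$ is much smaller than $ER_m$. We have to keep track of their energy as well.

\begin{proof}
Both $h$ and $u$ are convex. After mixing $Q$ with a small multiple of some $\PP_w$, $|w|=2$, we may assume $u(Q)<0$. We may also assume that $\mathcal O$ is open and is defined by finitely many bounded continuous functions of $\omega|_{[0,t_0]}$, with $t_0\in\mathbb N$. By \eqref{ent}, $E_Q|\omega(1)|^2<\infty$. Suppose that the first coordinate of $E_Q\omega(1)$ is non-negative; otherwise reverse the first axis in what follows. Fix $\eps>0$.

\medskip\noindent\textbf{Step 1: a continuum block.}
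Take $b\ge3$, $\delta\in(0,1)$ and $T\in\mathbb N$. Put $D=\lceil\delta T\rceil$ and $M=T+D$. A block consists of a \emph{core} with law $Q|_{[0,T]}$, followed by an independent \emph{connector}. The connector is a Brownian motion of duration $D$ with a random drift $w$, uniform in the unit disc around $(b,0)$. Let $\mu$ be the law of a block. By convexity of entropy,
\begin{equation}\label{blockH}
H_M(\mu)\le Th(Q)+D(b+1)^2/2 .
\end{equation}
Concatenate independent blocks, block $j$ occupying $I_j=[jM,(j+1)M]$. We estimate the mean of $U_M+\alpha(I_0,I_1)$. Each bound on $\alpha$ below holds for the mollified integrals, uniformly in the mollifier, and passes to $\alpha$ by Fatou's lemma.

\emph{Single pieces.} The mean energy of a core is at most $Tu(Q)$. That of a connector is negative, by \eqref{hu} and \eqref{drift}.

\emph{A core and an adjacent connector.} Seen from either of its ends, a connector is a Brownian motion with drift $\pm w$. Its mean occupation density is at most
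\[
\int_0^\infty p_s(x\mp ws)\dd s=\frac1\pi e^{\pm w\cdot x}K_0(|w||x|)\le C(b|x|)^{-1/2},
\]
where $K_0$ is the modified Bessel function. Khas'minskii's lemma gives $\EE\exp\int_0^T|\omega(t)|^{-1/2}\dd t\le e^{CT}$. By \eqref{ent},
\[
E_Q\int_0^T|\omega(t)|^{-1/2}\dd t\le(h(Q)+C)T.
\]
By reversibility of $\PP$, the same bound holds with $\omega(t)-\omega(T)$ in place of $\omega(t)$. So the two adjacent pairs contribute at most $C_Qb^{-1/2}T$.

\emph{The two connectors.} Condition on the drifts and on the core between them. Take a point $s$ time units before that core and one $t$ units after it. Their difference has density at most $1/(2\pi(s+t))$. The contribution is at most $\int_0^D\int_0^D(s+t)^{-1}\dd s\dd t\le2D$.

\emph{Core $0$ and block $1$.} They are separated by a connector, whose displacement has density at most $1/(\pi D^2)$. The contribution is at most $2M^2/D^2\le8/\delta^2$.

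In total,
\begin{equation}\label{near}
E_\mu\big[U_M+\alpha(I_0,I_1)\big]\le Tu(Q)+C_Qb^{-1/2}T+2D+8/\delta^2 .
\end{equation}

\medskip\noindent\textbf{Step 2: truncation and distant blocks.}
Let $\mu'$ be $\mu$ conditioned on the event that both $\dd\mu/\dd\PP$ and $\max_{t\le M}|\omega(t)|$ are at most $K$. For large $K$ we have $\mu'\le2\mu$, and \eqref{blockH} and \eqref{near} hold for $\mu'$ after adding $1$ to their right-hand sides.

Let $\Sigma_i$ be the sum of $i$ independent $\mu'$-block displacements. For large $K$, the first coordinate of $\Sigma_1/T$ has mean at least $\delta$ and second moment at most $C(Q,b)$. Apply Kolmogorov's inequality on dyadic time ranges. There is $i_0=i_0(Q,b,\delta)$ such that, with probability at least $1/2$, the first coordinate of $\Sigma_i/T$ exceeds $2$ for all $i\ge i_0$. Since $D\le T$, the strong Markov property gives
\[
\sup_x\sum_{i\ge0}\Pr(|\Sigma_i-x|\le D)\le2i_0 .
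\]

To bound $\alpha(I_0,I_j)$ for $j\ge2$, replace $\mu'$ by $2\mu$ in blocks $0$, $1$ and $j$ only. For $s,t\in[0,M]$, the difference $\omega(jM+t)-\omega(s)$ is then a sum of three independent terms. The first is $Dw$ from connector $1$, which is uniform on a disc of radius $D$. The second is a copy of $\Sigma_{j-2}$. The law of the third does not depend on $j$. The densities of these differences, summed over $j$, are thus at most $2i_0/(\pi D^2)$. Hence
\[
\sum_{j\ge2}E_{\mu'}\alpha(I_0,I_j)\le Ci_0/\delta^2,
\]
a bound that does not depend on $T$.

Choose, in this order, $b$ large, $\delta$ small, $T$ large and $K$ large. We obtain, for some $\eta>0$,
\begin{equation}\label{good}
E_{\mu'}\Big[U_M+\sum_{j\ge1}\alpha(I_0,I_j)\Big]\le-4\eta,\qquad H_M(\mu')\le M(h(Q)+\eps).
\end{equation}
Let $\hat Q$ be the law of the $\mu'$-concatenation, averaged over the shifts $\theta_0,\dots,\theta_{M-1}$. On $[0,t_0]$ its total variation distance from $Q$ is at most $(D+t_0)/M+\|\mu'-\mu\|_{\rm TV}$. So the same choices can ensure $\hat Q\in\mathcal O$.

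\medskip\noindent\textbf{Step 3: return to the lattice.}
All these parameters are now fixed. Define $\tilde P$ by tilting each successive group of $M$ coordinates, independently, with the density
\[
\frac1{z_m}\,\frac{\dd\mu'}{\dd\PP}(B)\,\mathbf 1\Big\{\max_{t\le M}|S^{(m)}(t)-B(t)|\le1\Big\},
\]
where the normalization $z_m$ tends to $1$. For large $m$ these densities are uniformly bounded, and they converge almost surely to $(\dd\mu'/\dd\PP)(B)$.

Let $W_j=\{S_i\colon jMm<i\le(j+1)Mm\}$ and $k=\lceil(n/m+t_0)/M\rceil$. Counting each site in the last block that visits it gives, for any $p\in\mathbb N$,
\[
V_{kM}\le\sum_{j<k}(Y_j+Y_j'),
\]
where
\[
Y_j=\frac{M\,ER_m-\#\big(W_j\setminus(W_{j+1}\cup\dots\cup W_{j+p})\big)}{\sigma_m},\qquad
Y_j'=\sum_{i>j+p}\frac{\#(W_j\cap W_i)}{\sigma_m}.
\]

The sets $W_0$ and $W_i$ can meet only if the rescaled displacement of blocks $1,\dots,i-1$ has norm at most $3(K+1)$. Under $\tilde P$ the block displacements are i.i.d.\ and bounded, and their mean converges to a non-zero vector. By Hoeffding's inequality this event has probability at most $Ce^{-ci}$, uniformly in large $m$. Given the intermediate blocks, the mean of $\#(W_0\cap W_i)$ is at most $C\sigma_m$, by \eqref{overlap} and the bound on two of the densities. So we can fix $p$ with $\tilde EY_0'\le\eta/4$. Then $\sum_{j<k}Y_j'\le\eta k$ with probability at least $3/4$.

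Next, $Y_0=V_{(p+1)M}-V_{pM}\circ\theta_M$. Lemma \ref{inv}, \eqref{superU} and \eqref{good} give
\[
\lim_{m\to\infty}\tilde EY_0=E_{\mu'}\Big[U_M+\sum_{j=1}^p\alpha(I_0,I_j)\Big]\le-4\eta .
\]
The $Y_j$ are stationary and $p$-dependent. Their variances are bounded in $m$, by Lemma \ref{subg}. So $\sum_{j<k}Y_j\le-3\eta k$ with probability tending to one.

The last $l=kMm-n$ steps before time $kMm$ involve a bounded number of blocks. By \eqref{rest}, with probability tending to one they visit at most $l\,r(m)+\eta k\sigma_m$ sites. When the last three events hold,
\[
R_n\ge kMm\,r(m)+2\eta k\sigma_m-l\,r(m)-\eta k\sigma_m\ge n\,r(m).
\]

Two further events have $\tilde P$-probability tending to one, by Chebyshev's inequality. The first is $L_{n,m}\in\mathcal O$. Indeed, the integrals of the test functions have means converging to their $\hat Q$-means, and variances $O(1/N)$. The second is that the logarithm of the density of the first $k$ groups is at most $kM(h(Q)+2\eps)$. Indeed, this logarithm is a sum of $k$ i.i.d.\ terms of bounded variance whose mean tends to $H_M(\mu')$.

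The event in the proposition depends only on the first $k$ groups. Undoing the tilt gives, eventually,
\[
P(A_{n,m},\,L_{n,m}\in\mathcal O)\ge\tfrac12e^{-kM(h(Q)+2\eps)}.
\]
Since $kM\sim N$ and $\eps$ is arbitrary, the proof is complete.
\end{proof}

\subsection{Equilibrium states have zero speed}\label{rot}

Put $Z_T(a)=\EE e^{-aU_T}$. Brownian scaling gives $Z_T(a)=a^{aT}Z_{aT}(1)$, as used in \cite{BCR}. By \eqref{Lambda}, locally uniformly in $a>0$,
\begin{equation}\label{f}
f(a):=-\lim_{T\to\infty}\frac1T\log Z_T(a)=a+a\log\frac\Lambda a .
\end{equation}
By \eqref{ent}, every law $\nu$ of finite entropy on $[0,T]$ satisfies
\begin{equation}\label{gibbs}
H_T(\nu)+aE_\nu U_T\ge-\log Z_T(a).
\end{equation}
Hence $h+au\ge f(a)$ on $\Sc$. We show that this inequality is strict for a moving state.

Bending a ballistic path at cone points is an idea of \cite{DH}. We use it in a different way. The path can be bent through any of $q$ small angles at an energy cost independent of $q$, while the entropy gained grows like $\log q$. No renewal structure is needed.

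\begin{proposition}\label{pivot}
If $Q\in\Sc$ is ergodic and $v=E_Q\omega(1)\ne0$, then $h(Q)+au(Q)>f(a)$ for every $a>0$.
\end{proposition}

\begin{proof}
We may assume $u(Q)<\infty$ and, after a rotation, $v=(|v|,0)$. Extend $Q$ to two-sided paths. By the ergodic theorem, $\omega(t)/t\to v$ as $|t|\to\infty$. So there is $K\in\mathbb N$ such that
\[
\mathcal G=\Big\{|\omega(t)-tv|\le\tfrac14|v|(K+|t|)\text{ for all }t\in\R\Big\}
\]
has probability at least $1/2$.

\medskip\noindent\textbf{Step 1: bending.}
Fix integers $q\ge2$, $\ell\ge4K$ and $k\ge1$. Sample $\omega$ from $Q$. Call the time $j\ell$, $1\le j<k$, \emph{good} if $\theta_{j\ell}\omega\in\mathcal G$. Given $\omega$, choose angles $\varphi=(\varphi_1,\dots,\varphi_k)$ in $\Theta=\{i/(2q)\colon 1\le i\le q\}$ as follows. The angle $\varphi_1$ is uniform. If $j\ell$ is good, then $\varphi_{j+1}$ is a fresh uniform angle. Otherwise $\varphi_{j+1}=\varphi_j$.

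Let $Y$ be the path on $[0,k\ell]$ whose increments on $[(j-1)\ell,j\ell]$ are those of $\omega$, rotated by $\varphi_j$. For each of the finitely many values of $\varphi$, this map preserves $\PP$. Also $Q\ll\PP$ on $[0,k\ell]$. So all $\PP$-almost sure identities for $U$ and $\alpha$ apply to both $\omega$ and $Y$.

\medskip\noindent\textbf{Step 2: energy.}
Consider an increment of $\omega$ of duration $d$ that starts or ends at a good time. Since $\cos\frac12>\frac34$, its first coordinate after rotation by any angle of $\Theta$ is at least $|v|(2d-K)/4$.

Suppose that $[s,t]$ contains $p\ge1$ good times. They cut it into at most $p+1$ such increments, and $p\le1+(t-s)/\ell$. So the first coordinate of $Y(t)-Y(s)$ is at least
\[
\tfrac14|v|\big(2(t-s)-(p+1)K\big)\ge\tfrac14|v|(t-s-2K).
\]
Hence two unit intervals on opposite sides of a good time $\tau$ have disjoint images under $Y$, unless both lie in $[\tau-4K,\tau+4K]$.

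The good times cut $[0,k\ell]$ into segments. On each segment $Y$ is a rigid image of $\omega$, and so has the same energy. By \eqref{superU}, the sum of these energies is at most $U_{k\ell}(\omega)$. Therefore
\[
U_{k\ell}(Y)\le U_{k\ell}(\omega)+\sum_{\tau\text{ good}}\alpha([\tau-4K,\tau],[\tau,\tau+4K])(Y).
\]
Given $\omega$, the two angles at a good time are uniform on $\Theta^2$. For any fixed pair of angles, the bent path is Brownian under $\PP$. So by \eqref{ent}, each of the $k-1$ possible times contributes in mean at most
\[
C_0=c^{-1}\Big(H_{8K}(Q)+\log\EE e^{c\,\alpha([0,4K],[4K,8K])}\Big),
\]
which is finite for small $c=c(K)>0$. The constant $C_0$ does not depend on $q$, $\ell$ or $k$. Thus
\begin{equation}\label{bentU}
EU_{k\ell}(Y)\le k\ell\,u(Q)+kC_0 .
\end{equation}

\medskip\noindent\textbf{Step 3: entropy.}
Let $\omega'=\omega|_{[0,k\ell]}$, let $\nu$ be the law of $Y$, and write $\Ent$ for Shannon entropy. The bijection $(\omega',\varphi)\mapsto(Y,\varphi)$ preserves the product of $\PP$ and the uniform law on $\Theta^k$. So the two pairs have the same entropy relative to this product. The chain rule gives
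\[
H_{k\ell}(\nu)=H_{k\ell}(Q)-\Ent(\varphi\mid\omega')+\Ent(\varphi\mid Y).
\]
Conditioning on more information decreases Shannon entropy, so
\[
\Ent(\varphi\mid\omega')\ge\Ent(\varphi\mid\omega)=\big(1+(k-1)Q(\mathcal G)\big)\log q\ge\tfrac k2\log q .
\]
Now guess $\varphi_j$ to be the element of $\Theta$ nearest to the argument of $Y(j\ell)-Y((j-1)\ell)$. The guess is wrong with probability at most $\eta_\ell=Q(|\arg\omega(\ell)|\ge1/(4q))$. Since $v\ne0$, we have $\eta_\ell\to0$ as $\ell\to\infty$ for fixed $q$. By Fano's inequality,
\[
\Ent(\varphi\mid Y)\le\sum_{j=1}^k\Ent(\varphi_j\mid Y)\le k(\log2+\eta_\ell\log q).
\]
Choose $q$ with $\frac12\log q\ge aC_0+3$. Then choose $\ell$ with $\eta_\ell\log q\le1$. Combining the entropy bounds with \eqref{gibbs} and \eqref{bentU},
\[
-\log Z_{k\ell}(a)\le k\ell\big(h(Q)+au(Q)\big)-k .
\]
Letting $k\to\infty$ gives $f(a)\le h(Q)+au(Q)-1/\ell$.
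\end{proof}

Both $h$ and $u$ are the averages of their values over the ergodic decomposition. For $h$ see \cite[Section 5.4]{DS}; for $u$ use the last expression in \eqref{hu}. By Proposition \ref{varprin} in the Appendix, $\Ec_a=\{h+au=f(a)\}$. So almost every ergodic component of a state in $\Ec_a$ is again in $\Ec_a$. By Proposition \ref{pivot}, these components have zero mean velocity. The $L^1$ ergodic theorem now gives
\begin{equation}\label{zero}
\lim_{T\to\infty}\frac{E_Q|\omega(T)|}T=0\qquad\text{for all }a>0\text{ and }Q\in\Ec_a .
\end{equation}

\subsection{Proof of the theorems and corollaries}\label{conclusion}

\begin{proof}[Proof of Theorems \ref{rate} and \ref{ldp}]
By Proposition \ref{varprin}, the minimum of $h$ on $\{u\le0\}$ is $\Lambda$. Propositions \ref{ub} and \ref{lb}, applied to the whole space, give Theorem \ref{rate}. Dividing their bounds by $P(A_{n,m})$ gives the large deviation principle. Goodness of $I$ and the description of its zero set are also part of Proposition \ref{varprin}.
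\end{proof}

\begin{proof}[Proof of Theorem \ref{subball}]
(a) Put $N=\lfloor T\rfloor$ and $a_N=aT/N$. Under Brownian scaling $\QQ_{a,T}$ becomes $\QQ_{a_N,N}$, and $a_N\to a$. If the claim fails, then along some sequence the event $\{\max_{t\le N}|B(t)|\ge\eps N\}$ has $\QQ_{a_N,N}$-probability $e^{-o(N)}$. Let $\nu$ be this measure conditioned on the event. Then
\begin{equation}\label{free}
H(\nu|P)+a_NE_\nu U_N=-\log Z_N(a_N)+o(N)=Nf(a)+o(N).
\end{equation}
Subtracting \eqref{gibbs}, at coupling $2a_N$, from twice \eqref{free} shows that $H(\nu|P)=O(N)$. Proposition \ref{compact} yields a limit $Q\in\Sc$ with $h(Q)+au(Q)\le f(a)$, so $Q\in\Ec_a$. The left side of \eqref{speed} is at least $\eps$. This contradicts \eqref{zero}.

(b) If the claim fails, then along some sequence the intersection of $A_{n,m}$ with the displacement event has probability $e^{-(\Lambda+o(1))N}$. Let $\nu$ be $P$ conditioned on this intersection. As in Proposition \ref{ub}, $E_\nu V_N\le o(N)$. So any limit $Q$ in Proposition \ref{compact} has $h(Q)\le\Lambda$ and $u(Q)\le0$, which means $Q\in\Ec_\Lambda$. Again \eqref{speed} contradicts \eqref{zero}.
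\end{proof}

\begin{proof}[Proof of Corollaries \ref{bcr} and \ref{explicit}]
Suppose that $\kappa/x-\kappa/r(m)\to0$. By \eqref{mean}, for each $\eps\in(0,1)$ the number $x$ eventually lies between $r(\lfloor(1+\eps)m\rfloor)$ and $r(\lfloor(1-\eps)m\rfloor)$. Theorem \ref{rate} then gives
\begin{equation}\label{sandwich}
\log P(R_n\ge xn)\sim-\Lambda n/m .
\end{equation}

For Corollary \ref{bcr}, take $m=\lfloor n/b_n\rfloor$. Then $G(n)-G(m)=O(\log b_n)=o(\sqrt{G(n)})$. So \eqref{mean} gives
\[
r(m)=r(n)+\frac{G(n)-G(m)+o(1)}{G(n)^2},
\]
and \eqref{sandwich} applies.

Under \eqref{cS} we have $\kappa/r(m)=\log(c_Sm)+o(1)$. Hence
\begin{equation}\label{master}
\log P(R_n\ge xn)\sim-\Lambda c_S\,ne^{-\kappa/x}\qquad\text{as }x\to0\text{ and }ne^{-\kappa/x}\to\infty.
\end{equation}
Part (a) of Corollary \ref{explicit} is the case $x=b/\log n$ or $x=\theta r(n)$. For part (b), choose $n=n(x)$ so large that $ne^{-\kappa/x}\ge1/x$ and that $-n^{-1}\log P(R_n\ge xn)$ is within $xe^{-\kappa/x}$ of $\psi(x)$.

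For part (c), write $\bar R_n=R_n-ER_n$. By \eqref{master}, for fixed $t>0$,
\[
P\Big(\bar R_n\ge\frac{\kappa n}{\log^2n}\log(t\log\log n)\Big)=(\log n)^{-\Lambda t+o(1)} .
\]
Let $n_k=\lfloor\exp(k^c)\rfloor$. If $\Lambda t<1$, take $c>1$ with $c\Lambda t<1$. Apply the second Borel--Cantelli lemma to the independent ranges over $(n_{k-1},n_k]$. Since $n_{k-1}=o(\sigma_{n_k})$, the upper limit in (c) is at least $\log t$.

If $\Lambda t>1$, take $c<1$ with $c\Lambda t>1$. The first Borel--Cantelli lemma bounds the upper limit along $(n_k)$ by $\log t$. For $l\le n_{k+1}-n_k=O(k^{c-1}n_k)$, \eqref{overlap} gives
\[
\bar R_{n_k+l}\le\bar R_{n_k}+\bar R'_l+o(\sigma_{n_k}),
\]
where $\bar R'_l$ is the centred range over $(n_k,n_k+l]$. By Lemma \ref{subg}, $P(\bar R'_l>\eps\sigma_{n_k})\le\exp(-c'\eps^2k^{2-2c})$. As $\bar R'_l$ is $1$-Lipschitz in $l$, it suffices to consider $O(k^3)$ values of $l$, spaced $n_k/\log^3n_k$ apart. Hence $\max_l\bar R'_l\le o(\sigma_{n_k})$ almost surely, and the bound extends to all $n$.
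\end{proof}

\section{Appendix}

\subsection{Properties of the rate function}

The following proposition uses only Proposition \ref{compact}, \eqref{f} and \eqref{gibbs}.

\begin{proposition}\label{varprin}
\begin{enumerate}
\item For $a>0$, $\min_\Sc(h+au)=f(a)$. The measures $N^{-1}\sum_{i<N}\QQ_{a,N}\circ\theta_i^{-1}$ are tight, and all their limit points lie in $\Ec_a$.
\item Every $Q\in\Ec_a$ has $h(Q)=a$ and $u(Q)=\log(\Lambda/a)$.
\item The minimum of $h$ on $\{Q\in\Sc\colon u(Q)\le0\}$ is $\Lambda$, and it is attained exactly on $\Ec_\Lambda$.
\item The function $I$ has compact level sets.
\end{enumerate}
\end{proposition}

\begin{proof}
1. We know that $h+au\ge f(a)$. For $\nu=\QQ_{a,N}$ there is equality in \eqref{gibbs}. Comparing with \eqref{gibbs} at coupling $2a$ gives
\[
H_N(\nu)\le\log Z_N(2a)-2\log Z_N(a)=O(N).
\]
By Proposition \ref{compact}, limit points exist and satisfy $h+au\le f(a)$.

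2. The function $b\mapsto h(Q)+bu(Q)-f(b)$ is non-negative and vanishes at $b=a$. So $u(Q)=f'(a)=\log(\Lambda/a)$, and then $h(Q)=a$.

3. If $u(Q)\le0$, then $h(Q)\ge h(Q)+\Lambda u(Q)\ge f(\Lambda)=\Lambda$. Equality forces $Q\in\Ec_\Lambda$. The converse follows from part 2.

4. The set $\{Q\in\Sc\colon h(Q)\le c\}$ is compact, by (E1) and lower semicontinuity of entropy. On this set $Q\mapsto E_QU_T$ is lower semicontinuous, by the argument for \eqref{lsc} with $m=\infty$. Hence so is $u=\sup_TE_QU_T/T$.
\end{proof}

\subsection{Technical supplement}

The two lemmas are variants of results in \cite{JP,LG,BCR}. We prove them in the form needed here, using the decompositions of the range from \cite{LG}.

\begin{proof}[Proof of Lemma \ref{subg}]
For a bounded centred variable $Y$, let $s(Y)$ be the least $s\ge0$ such that $Ee^{\lambda Y}\le e^{\lambda^2s^2/2}$ for all $\lambda\ge0$. By H\"older's inequality $s$ is subadditive. For independent summands $s^2$ is subadditive. Also $\operatorname{Var}Y\le s(Y)^2$. If $J\ge0$, then the inequality $e^{-x}\le1-x+x^2/2$, $x\ge0$, gives $s(EJ-J)^2\le EJ^2$.

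Split $R_l$ into the ranges of two halves, minus their overlap $J$. By \eqref{overlap}, the numbers $s_l=s(R_l-ER_l)$ satisfy
\[
s_l\le\big(s_{\lfloor l/2\rfloor}^2+s_{\lceil l/2\rceil}^2\big)^{1/2}+C\sigma_l .
\]
Both $\sigma_{\lfloor l/2\rfloor}/\sigma_l$ and $\sigma_{\lceil l/2\rceil}/\sigma_l$ tend to $1/2$, and $\sqrt2/2<1$. By induction $s_l\le C'\sigma_l$.

For \eqref{rest} it remains to show that $ER_l-l\,r(m)\le C\sigma_m$. For $l\ge m$ the left side is non-positive, as $r$ is non-increasing. For $l<m$ it is at most $ER_l+ER_{m-l}-ER_m$, for the same reason. This is the mean of an overlap, so \eqref{overlap} applies.
\end{proof}

\begin{proof}[Proof of Lemma \ref{inv}]
Fix $0<s<t$. Let $J(s,t)$ count the sites visited in both $(0,sm]$ and $(sm,tm]$. We first show that
\begin{equation}\label{joint}
J(s,t)/\sigma_m\longrightarrow\alpha([0,s],[s,t])(B)\quad\text{in }L^1(P).
\end{equation}
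For a finite set $W\subset\Z^2$, let $\rho_W$ be $\sqrt{\det\Gamma}/r(m)$ times the indicator of $(m\Gamma)^{-1/2}(W+[-\frac12,\frac12)^2)$. Then
\[
\int\rho_W=\frac{\#W}{ER_m},\qquad2\pi\langle\rho_W,\rho_{W'}\rangle=\frac{\#(W\cap W')}{\sigma_m}.
\]
Put $i=\lfloor sm\rfloor$. Let $\rho^-$ and $\rho^+$ correspond to the independent sets $\{S_j-S_i\colon0\le j<i\}$ and $\{S_j-S_i\colon i<j\le tm\}$. Then $2\pi\langle\rho^-,\rho^+\rangle$ differs from $J(s,t)/\sigma_m$ by at most $1/\sigma_m$.

By \eqref{mean} and Lemma \ref{subg}, $R_{\lfloor ym\rfloor}/ER_m\to y$ in $L^2$ for each $y>0$. So new sites are discovered at an asymptotically constant rate. Together with $S^{(m)}\to B$, this shows that the measures $\rho^\pm(x)\dd x$ converge weakly, in probability, to the occupation measures of $B-B(s)$ over $[s,t]$ and $[0,s]$ respectively. Their total masses converge in $L^2$. This has two consequences.

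First, for fixed $\eps$, the quantity $2\pi\langle\rho^-,p_\eps*\rho^+\rangle$ converges in probability to the mollified integral defining $\alpha([0,s],[s,t])$.

Second, the functions $g_m^\pm(x,y)=E[\rho^\pm(x)\rho^\pm(y)]$ converge weakly to the two-point occupation densities $g^\pm$ of Brownian motion. Now $\|g_m^\pm\|_2^2=E\langle\rho^\pm,\tilde\rho^\pm\rangle^2$, where $\tilde\rho^\pm$ is an independent copy. Likewise $\|g^\pm\|_2^2$ is the second moment of the intersection local time of two independent Brownian motions. By \eqref{legall} and scaling, the norms converge. Hence $g_m^\pm\to g^\pm$ strongly in $L^2(\R^4)$.

Writing $D_\eps\rho=\rho-p_\eps*\rho$, we obtain
\[
E\langle\rho^-,D_\eps\rho^+\rangle^2=\langle g_m^-,(D_\eps\otimes D_\eps)g_m^+\rangle\xrightarrow[m\to\infty]{}\langle g^-,(D_\eps\otimes D_\eps)g^+\rangle\xrightarrow[\eps\downarrow0]{}0 .
\]
This proves \eqref{joint} in probability. The $L^2$ bound \eqref{overlap} upgrades it to $L^1$.

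Finally, let $t_j=jT/k$. Then $R_{Tm}$ is the sum of the ranges over the $k$ intervals $(t_{j-1}m,t_jm]$, minus $\sum_{j=2}^kJ(t_{j-1},t_j)$. After centring and dividing by $\sigma_m$, the sum of these independent ranges has $L^2$ norm at most $CT/\sqrt k$ for large $m$, by Lemma \ref{subg}. Similarly, by \eqref{superU} and scaling, $2\pi\gamma_T$ is within $CT/\sqrt k$ in $L^2$ of the centred sum of the variables $\alpha([0,t_{j-1}],[t_{j-1},t_j])$. Apply \eqref{joint} and let $k\to\infty$:
\[
\frac{ER_{Tm}-R_{Tm}}{\sigma_m}\longrightarrow2\pi\gamma_T(B)\quad\text{in }L^1(P).
\]
By \eqref{mean}, $(T\,ER_m-ER_{Tm})/\sigma_m\to T\log T$. Adding the two limits proves the lemma.
\end{proof}

\section{Notation Glossary}\label{glossary}

\subsection{Scales}
\begin{enumerate}
\item $\kappa=2\pi\sqrt{\det\Gamma}$, and $G(m)$ is the expected number of visits to $0$ up to time $m$.
\item $m$ is the length of a unit block, and $N=\lfloor n/m\rfloor$ is the number of such blocks.
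\item $r(m)=ER_m/m$, and $\sigma_m=mr(m)^2/\kappa$ is the fluctuation scale of $R_m$.
\end{enumerate}

\subsection{Measures and functionals}
\begin{enumerate}
\item $P$ governs the walk and its coupling with $B$. The measures $\PP$, $\PP_w$ and $\QQ_{a,T}$ are Wiener measure, Wiener measure with drift $w$, and the Edwards measure.
\item $\alpha$ is $2\pi$ times the intersection local time. The energy is $U_T=2\pi\gamma_T+T\log T$, and $V_T$ is its lattice counterpart.
\item $h$ and $u$ are the specific entropy and energy, $f(a)=\min(h+au)$, and $\Ec_a$ is the set of minimizers.
\end{enumerate}

\end{document}
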